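# Two is the approximation threshold for diameter and radius in the CONGEST model

Claude

*Autonomous unpublished manuscript*

**Abstract.** One breadth-first search gives a 2-approximation of the diameter $D$ and of the radius of an unweighted undirected network in $O(D)$ rounds. We prove that, for every $\varepsilon>0$, a $(2-\varepsilon)$-approximation of either parameter requires $n^{\Omega(\varepsilon/\log(2/\varepsilon))}$ rounds in the CONGEST model. The bound is unconditional and holds for randomized algorithms on networks of constant diameter. Polynomial lower bounds were previously known only for ratios below $11/6$ for diameter and below $3/2$ for radius. We also prove an $\Omega(\sqrt n/\log n)$ bound, tight up to logarithmic factors, for approximating all eccentricities within any ratio in $[5/3,2)$.

The main tool extends any graph to a polynomially larger graph of diameter at most $k$. An original edge that was on no cycle shorter than $2k$ keeps that property.

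## 1. Introduction

In the CONGEST model, the $n$ nodes of a connected network communicate in synchronous rounds, sending $O(\log n)$ bits along each edge per round. All networks in this paper are unweighted and undirected. An *$(\alpha,\beta)$-approximation* of a value $z$ is a number $\hat z$ with $z\le \hat z\le\alpha z+\beta$.

The eccentricity of any one node determines the diameter and the radius within a factor of 2. We ask whether any constant ratio below 2 can be achieved in $n^{o(1)}\cdot\mathrm{poly}(D)$ rounds.

### Previous results

Frischknecht, Holzer and Wattenhofer [FHW] proved that exact diameter requires $\tilde\Omega(n)$ rounds. Abboud, Censor-Hillel and Khoury [ACK] proved the same bound for approximating diameter or radius within $3/2-\varepsilon$, and all eccentricities within $5/3-\varepsilon$.

Grossman, Khoury and Paz [GKP] went beyond $3/2$ for diameter. They showed that the ratios $5/3-\varepsilon$, $7/4-\varepsilon$ and $11/6-\varepsilon$ require $\tilde\Omega(n^{1/3})$, $\tilde\Omega(n^{1/4})$ and $\tilde\Omega(n^{1/6})$ rounds, respectively. Their method uses generalized polygons, which are bipartite graphs of diameter $k$ and girth $2k$. Finite generalized polygons of minimum degree at least three do not exist for $k>8$ [FH], so this method cannot approach the ratio 2.

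On the algorithmic side, Ancona, Censor-Hillel, Dalirrooyfard, Efron and Vassilevska Williams [ACDEV] implemented the scheme of Cairo, Grossi and Rizzi [CGR]. Up to additive constants, they obtain:

- ratio $2-2^{-j}$ for diameter and radius in $\tilde O(n^{1/(j+1)}+D)$ rounds;
- ratio $5/3$ for all eccentricities in $\tilde O(\sqrt n+D)$ rounds.

They list as open the range $[3/2,2)$ for diameter and radius, and the range above $5/3$ for eccentricities.

Lower bounds for ratio $2-\varepsilon$ are known in weighted networks [HP, ACDEV]. To my knowledge, no previous result excluded an $O(D+\mathrm{polylog}\,n)$-round algorithm with ratio $11/6$ for unweighted diameter, or with ratio $1.51$ for unweighted radius.

### New results

For an integer $k\ge2$, put
$$r=\lfloor\log_2k\rfloor+1,\qquad \lambda=4kr .$$
All round lower bounds hold for randomized algorithms with success probability $2/3$. The hidden constants in Theorems 1 and 2 do not depend on $k$, $\varepsilon$ or $\beta$.

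**Theorem 1.** Let $k\ge6$ and $n\ge2^\lambda$. Each of the following tasks requires $\Omega(n^{1/\lambda}/\log n)$ rounds, even on $n$-node networks of diameter $O(k)$:

- (a) distinguishing diameter at most $k+4$ from diameter at least $2k-1$;
- (b) distinguishing radius at most $k+3$ from radius at least $2k$.

**Theorem 2.** Let $0<\varepsilon\le1$ and $k=\lceil14/\varepsilon\rceil$. Let $\beta\ge1$ be an integer and $n\ge\beta\,2^{2\lambda}$. A $(2-\varepsilon,\beta)$-approximation of the diameter, or of the radius, requires
$$\Omega\!\left(\frac{(n/\beta)^{\delta}}{\log n}\right)\text{ rounds},\qquad\text{where }\ \delta=\frac1{2\lambda}=\Theta\!\left(\frac{\varepsilon}{\log(2/\varepsilon)}\right),$$
even on networks of diameter $O(\beta/\varepsilon)$.

So 2 is exactly the best constant ratio achievable in $n^{o(1)}\mathrm{poly}(D)$ rounds, for both parameters. Since $\varepsilon$ may depend on $n$, the theorem also excludes ratio $2-(\log n)^{-\gamma}$ in $\mathrm{poly}(D,\log n)$ rounds, for every fixed $0<\gamma<1$. The algorithms above show that $\delta$ must tend to zero with $\varepsilon$.

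**Theorem 3.** For constants $0<\varepsilon\le1$ and $\beta\ge0$, a $(2-\varepsilon,\beta)$-approximation of all eccentricities requires $\Omega(\sqrt n/\log n)$ rounds, even on networks of constant diameter.

This matches the $5/3$-approximation of [ACDEV] up to logarithmic factors. Their reduction to single-source shortest paths, run with BFS, gives ratio 2 in $\tilde O(D)$ rounds. Hence, allowing additive constants in the estimates, the exponent of $n$ for eccentricities is $1$ for ratios below $5/3$, is $1/2$ on $[5/3,2)$, and is $0$ from 2 onward.

Section 8 gives consequences for quantum algorithms and for local certification.

### The idea and its origin

Dalirrooyfard and Wein [DW], and independently Li [Li], obtained a gap of $k$ versus $2k-1$ for sequential directed diameter under SETH. The graph of [DW] builds on Backurs et al. [BRSVW]. A vertex stores part of a source and part of a target, and a step trades one unit of the first for one unit of the second. The key insight of [DW] is that changing different parts of the stored data should have different costs. This keeps even the auxiliary vertices within distance $k$, while one incompatible pair is $2k-1$ apart. Dalirrooyfard, Li and Vassilevska Williams [DLV] extended the gap to undirected graphs, using several stacks under a total size budget.

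These graphs do not directly give communication lower bounds, because the input that determines them is much smaller than their layers. We apply the same principle to an arbitrary base graph.

An auxiliary vertex stores a few base vertices, each with a weight equal to the number of steps needed to forget it. Base vertices may be stored together only if the open balls around them, with these weights as radii, are disjoint. The endpoints of a base edge therefore cannot trade weight: one must be forgotten before the other is learned, which takes about $2k$ steps. All weights may change in the same step, and this lets us store only $O(\log k)$ base vertices at a time.

The resulting graph replaces the generalized polygons of [GKP] and exists for every $k$. For radius, we additionally pass to a double cover.

## 2. Preliminaries

Nodes have distinct identifiers and know $n$ and their neighbors' identifiers. Every node outputs the diameter or radius estimate. For eccentricities, each node outputs an estimate of its own eccentricity. We write $x_+=\max(x,0)$, and $d_G$ for distance in $G$, which may be infinite.

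In set disjointness, Alice holds $X$ and Bob holds $Y$, both subsets of a universe of size $m$. Deciding whether $X\cap Y=\emptyset$ with error at most $1/3$ requires $\Omega(m)$ bits of communication, even with shared randomness [KS, R]. We use the standard simulation argument, as in [FHW].

**Lemma 4.** Let $G_{X,Y}$ be connected networks on a fixed set $V_A\sqcup V_B$ of $n$ nodes. Suppose the edges inside $V_A$ depend only on $X$, the edges inside $V_B$ depend only on $Y$, and the cut consists of $c$ fixed edges. If the outputs in $V_A$ of a $\tau$-round algorithm decide disjointness with probability at least $2/3$, then $\tau=\Omega(m/(c\log n))$.

*Proof.* Alice simulates $V_A$ and Bob simulates $V_B$. They exchange only the messages crossing the cut, which takes $O(\tau c\log n)$ bits. ∎

We also need a standard greedy construction.

**Lemma 5.** For integers $k,q\ge2$, there is a graph $H$ with $M=q^{2k}$ vertices and $m$ edges, where $qM/4\le m\le qM/2$, that has no cycle shorter than $2k$.

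*Proof.* Take an edge-maximal graph on $M$ vertices with maximum degree at most $q$ and no cycle shorter than $2k$. Any two vertices of degree less than $q$ are within distance $2k-2$, since otherwise we could join them. So there are at most $\sum_{i=0}^{2k-2}q^i\le2q^{2k-2}\le M/2$ such vertices. All other vertices have degree exactly $q$. ∎

## 3. The completion theorem

**Theorem 6.** Let $k\ge2$, let $\Gamma$ be a finite graph, and let $\emptyset\ne W\subseteq V(\Gamma)$. There is a graph $F$ with $V(F)\cap V(\Gamma)=W$, having no edge inside $W$, with the following properties.

1. $|V(F)|\le(k|W|+1)^r$, and some vertex $o$ is within distance $k$, in $F$, of every vertex of $F$.
2. Any two vertices of $F$ are within distance $k$ in $F\cup\Gamma$. The same holds in $F\cup\Gamma'$ for every spanning subgraph $\Gamma'$ of $\Gamma$ that preserves the distances between vertices of $W$.
3. If an edge of $\Gamma$ lies on no cycle shorter than $2k$ in $\Gamma$, then it lies on no cycle shorter than $2k$ in $F\cup\Gamma$.

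### 3.1 Construction and property 1

Let $c_1=1$ and $c_i=2^{i-2}$ for $i\ge2$. Thus $c_i=c_1+\dots+c_{i-1}$ for $i\ge2$. For a function $a:W\to\mathbb R_{\ge0}$ with sorted values $a_1\ge a_2\ge\cdots$, define its *cost*
$$\Phi(a)=\sum_i c_ia_i=a_1+a_2+2a_3+4a_4+\cdots .$$
The cost is monotone: if $a\le b$ pointwise, then $\Phi(a)\le\Phi(b)$.

A *profile* is a function $a:W\to\mathbb Z_{\ge0}$ satisfying

- **(P1)** $\Phi(a)\le k$;
- **(P2)** $a(u)+a(v)\le d_\Gamma(u,v)$ for all distinct $u,v\in\operatorname{supp}a$.

By (P1), every value of a profile is at most $k$, and the values at any two distinct vertices sum to at most $k$.

The vertices of $F$ are the profiles. Distinct profiles $a,b$ are adjacent when $|a(u)-b(u)|\le1$ for every $u\in W$. We identify $u\in W$ with the profile $k\mathbf 1_u$, which has value $k$ at $u$ and zero elsewhere. Since $k\ge2$, no two such profiles are adjacent.

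A profile with support size $s\ge1$ has cost at least $c_1+\dots+c_s=2^{s-1}$, so $s\le r$. It is therefore described by a list of $r$ entries, each either blank or a pair in $W\times\{1,\dots,k\}$. This gives the size bound.

Let $o$ be the zero profile. For any profile $a$, the functions $(a-t)_+$ for $t=0,\dots,k$ are profiles and lead from $a$ to $o$ in at most $k$ steps. This proves property 1.

### 3.2 Short paths: property 2

For $u\in W$ and real $t\ge0$, let $a^{u,t}$ be the result of moving $a$ toward $u$ for time $t$:
$$a^{u,t}(u)=a(u)+t,\qquad a^{u,t}(w)=(a(w)-t)_+\quad\text{for }w\ne u .$$

**Lemma 7.** If $\Phi(a)\le k$ and $0\le t\le k-a(u)$, then $\Phi(a^{u,t})\le k$.

*Proof.* Let $t^*=\max_{w\ne u}a(w)$, with $t^*=0$ if $W=\{u\}$. If $t\ge t^*$, then $\Phi(a^{u,t})=a(u)+t\le k$.

It remains to show that the continuous, piecewise linear function $t\mapsto\Phi(a^{u,t})$ is nonincreasing on $[0,t^*]$. Near all but finitely many $t\in(0,t^*)$, the support of $a^{u,t}$ has a constant size $s\ge2$, and the value at $u$ has a constant rank $i\le s$. That value has slope $1$, and the other positive values have slope $-1$. So the cost has slope
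$$c_i-\sum_{j\le s,\ j\ne i}c_j .$$
For $i\ge2$ this is nonpositive because $c_i=\sum_{j<i}c_j$. For $i=1$ it is nonpositive because $c_1=c_2$. ∎

**Lemma 8.** If $a$ is a profile and $u\in\operatorname{supp}a$, then $d_F(a,u)\le k-a(u)$.

*Proof.* Consider $a^{u,t}$ for $t=0,1,\dots,k-a(u)$. Each satisfies (P1) by Lemma 7. Its support is contained in that of $a$, and the sum of its values at two distinct support vertices is at most their sum in $a$. So (P2) holds too. Consecutive profiles are adjacent. The last one is $k\mathbf 1_u$, because $a(w)\le k-a(u)$ for every $w\ne u$. ∎

Now let $a$ and $b$ be any two profiles.

**Case 1.** There are $u\in\operatorname{supp}a$ and $v\in\operatorname{supp}b$, possibly equal, with $d_\Gamma(u,v)\le a(u)+b(v)-k$.

Go from $a$ to $u$ by Lemma 8, follow a shortest path to $v$ in $\Gamma$ (or in $\Gamma'$), and go from $v$ to $b$ by Lemma 8. The length is at most
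$$(k-a(u))+d_\Gamma(u,v)+(k-b(v))\le k .$$

**Case 2.** Otherwise,
$$a(u)+b(v)-k<d_\Gamma(u,v)\qquad\text{for all }u\in\operatorname{supp}a,\ v\in\operatorname{supp}b. \tag{1}$$
We forget $a$ and learn $b$ at the same time. For $t=0,\dots,k$, define pointwise
$$z_t=\max\{(a-t)_+,\ (b-k+t)_+\}.$$
Then $z_0=a$ and $z_k=b$, and consecutive functions differ by at most 1 in each coordinate. It suffices to show that every $z_t$ is a profile.

*Condition (P2).* Take distinct $u,v\in\operatorname{supp}z_t$. If both values come from $a$, or both come from $b$, then (P2) is inherited. Otherwise, say $z_t(u)=a(u)-t$ and $z_t(v)=b(v)-k+t$. Their sum is $a(u)+b(v)-k$, which is less than $d_\Gamma(u,v)$ by (1).

*Condition (P1).* Exchanging $a$ with $b$ and $t$ with $k-t$ if necessary, assume $t\le k/2$. If $(b-k+t)_+$ is identically zero, then $z_t\le a$ and we are done.

Otherwise some $v$ has $b(v)>k-t\ge k/2$. This $v$ is unique, since two values of $b$ sum to at most $k$. Put $t_0=k-b(v)$, so that $0\le t_0<t$. We have $a(v)\le t_0$: this is trivial if $a(v)=0$, and otherwise it follows from (1) with $u=v$.

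Hence $\bar a=(a-t_0)_+$ satisfies $\bar a(v)=0$ and $\Phi(\bar a)\le k$. Moreover, $z_t(v)=t-t_0$, and $z_t(w)=(a(w)-t)_+$ for $w\ne v$. Thus $z_t=\bar a^{\,v,\,t-t_0}$, and Lemma 7 gives $\Phi(z_t)\le k$.

This proves property 2.

### 3.3 No short cycles: property 3

Let $f=xy$ be an edge of $\Gamma$ that lies on no cycle shorter than $2k$ in $\Gamma$. Write $\rho=d_{\Gamma-f}$, so that $\rho(x,y)\ge2k-1$.

Regard every vertex $z$ of $F\cup\Gamma$ as a function on $V(\Gamma)$. A profile is extended by zero, and a vertex $w$ of $\Gamma$ is the function $k\mathbf 1_w$. These conventions agree on $W$. Define
$$P_x(z)=\max_{u\in V(\Gamma)}\bigl(z(u)-\rho(u,x)\bigr)_+,\qquad P_y(z)=\max_{u\in V(\Gamma)}\bigl(z(u)-\rho(u,y)\bigr)_+ .$$

Each of these functions changes by at most 1 along every edge of $(F\cup\Gamma)-f$. For an edge of $F$, this holds because each coordinate of $z$ changes by at most 1. For an edge of $\Gamma-f$, it holds because $P_x(w)=(k-\rho(w,x))_+$ for $w\in V(\Gamma)$, and likewise for $P_y$. Also, $P_x(x)=P_y(y)=k$.

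Suppose $(F\cup\Gamma)-f$ has an $x$–$y$ path of length at most $2k-2$. Some vertex $z$ on it is within $k-1$ steps of both ends, so $P_x(z)\ge1$ and $P_y(z)\ge1$. Hence there are $u,v\in\operatorname{supp}z$ with
$$\rho(u,x)\le z(u)-1,\qquad \rho(v,y)\le z(v)-1 .$$
If $u=v$, then $\rho(x,y)\le2k-2$, a contradiction. If $u\ne v$, then $z$ is a profile, and the route through $f$ gives
$$d_\Gamma(u,v)\le\rho(u,x)+1+\rho(y,v)\le z(u)+z(v)-1 ,$$
contradicting (P2). This proves property 3, and Theorem 6 follows. ∎

## 4. The diameter networks

Fix $k,q\ge2$, take $H$ from Lemma 5, and put $W=V(H)$. The inputs are sets $X,Y\subseteq E(H)$.

**The base graph.** The graph $\Gamma_X$ has the vertices of $W$, a copy $u'$ of each $u\in W$, and two vertices $p_{e,u},p_{e,v}$ for each edge $e=uv$ of $H$. Its edges are:

- $uu'$ for every $u\in W$;
- $uv$ for every $uv\in E(H)\setminus X$;
- the three edges of the path $u',\,p_{e,u},\,p_{e,v},\,v'$, for every $e=uv\in E(H)$.

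Let $f_e=p_{e,u}p_{e,v}$ be the middle edge of this path.

**The network.** Apply Theorem 6 to $(\Gamma_X,W)$ to obtain $F_X$, which depends only on $X$. Define
$$G_{X,Y}=(F_X\cup\Gamma_X)-\{f_e:e\in Y\}.$$
We allow any number of extra leaves attached to $o$, for padding.

Alice holds $V(F_X)$ and the leaves. Bob holds the vertices $u'$ and $p_{e,u}$. Alice's side depends only on $X$, Bob's side depends only on $Y$, and the cut consists of the $M$ edges $uu'$. Every vertex is within distance 2 of $V(F_X)$. By property 1, the network is always connected and has diameter at most $2k+4$.

**Lemma 9.** If $X\cap Y=\emptyset$, then $G_{X,Y}$ has diameter at most $k+4$. Otherwise its diameter is at least $2k-1$.

*Proof.* Suppose the sets are disjoint. Consider a shortest path in $\Gamma_X$ between two vertices of $W$. If it uses $f_e$ for some $e=uv\in Y$, then it uses the whole segment $u',p_{e,u},p_{e,v},v'$, whose inner vertices have degree two. Since $e\notin X$, we may replace that segment by $u',u,v,v'$, which has the same length.

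So deleting the edges $f_e$ with $e\in Y$ preserves distances between vertices of $W$. By property 2, any two vertices of $F_X$ are within distance $k$ in $G_{X,Y}$. The diameter is therefore at most $k+4$.

Now suppose $e=uv\in X\cap Y$. Map each $w\in W$, its copy $w'$, and all vertices $p_{e',w}$ to $w$. Because $e\in X$, this sends every edge of $\Gamma_X-f_e$ to a single vertex or to an edge of $H-e$. Therefore
$$d_{\Gamma_X-f_e}(p_{e,u},p_{e,v})\ge d_{H-e}(u,v)\ge2k-1 .$$
By property 3, the two endpoints of $f_e$ are also at distance at least $2k-1$ in $(F_X\cup\Gamma_X)-f_e$. Because $e\in Y$, the network is a subgraph of this graph, apart from the padding leaves, which shorten no path. ∎

## 5. The radius networks

Take the same $H$ and $W=V(H)$. Apply Theorem 6 to $(H,W)$ and put $K=F\cup H$. Then $K$ has diameter at most $k$, and every cycle of $K$ containing an edge of $H$ has length at least $2k$.

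Fix an edge $e_0$ of $H$. The inputs are sets $X,Y\subseteq E(H)\setminus\{e_0\}$. Call an edge of $K$ *twisted* if it belongs to $X\cup\{e_0\}$.

**Alice's side** is a double cover $K_X$ of $K$, with vertex set $V(K)\times\mathbb Z_2$. For each edge $zw$ of $K$ and each $i\in\mathbb Z_2$, join $(z,i)$ to $(w,i+1)$ if the edge is twisted, and to $(w,i)$ otherwise. We allow padding leaves at $(o,0)$.

**Bob's side** has a vertex $u'$ for each $u\in W$, and an edge $u'v'$ for each $uv\in Y$.

The cut consists of the $M$ edges joining $u'$ to $(u,0)$. Call this network $R_{X,Y}$.

No edge of $F$ is twisted, so each $(z,i)$ is within distance $k$ of $(o,i)$. The lifts of $e_0$ join the two sheets. Hence $R_{X,Y}$ is always connected and has diameter $O(k)$.

**Lemma 10.** If $X\cap Y=\emptyset$, then $R_{X,Y}$ has radius at least $2k$. Otherwise its radius is at most $k+3$.

*Proof.* We first show that, for every vertex $z$ of $K$,
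$$d_{K_X}\bigl((z,0),(z,1)\bigr)\ge2k. \tag{2}$$
A path between these vertices projects to a closed walk in $K$ with an odd number of traversals of twisted edges. Consider the set of edges that the walk traverses an odd number of times. This set contains a twisted edge. It also has even degree at every vertex, so it decomposes into cycles. One of these cycles contains an edge of $H$ and so has length at least $2k$. This proves (2).

Suppose $X\cap Y=\emptyset$. Let $\pi$ fix the vertices of $K_X$, send each $u'$ to $(u,0)$, and send the leaves to $(o,0)$. No edge of $Y$ is twisted, so $\pi$ sends every network edge to an edge or a vertex of $K_X$. Thus $\pi$ does not increase distances. Take any network vertex $w$ and write $\pi(w)=(z,i)$. By (2), $w$ is at distance at least $2k$ from $(z,i+1)$. So every eccentricity is at least $2k$.

Now suppose $uv\in X\cap Y$. The paths
$$v',\ u',\ (u,0)\qquad\text{and}\qquad v',\ (v,0),\ (u,1)$$
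put $v'$ within distance 2 of both lifts of $u$. For any vertex $(z,i)$, a shortest $z$–$u$ path in $K$ lifts to a path of length at most $k$ from $(z,i)$ to one of the lifts of $u$. So $v'$ is within distance $k+2$ of every vertex of $K_X$. Every other network vertex has a neighbor in $K_X$. Hence $v'$ has eccentricity at most $k+3$. ∎

## 6. Proofs of Theorems 1 and 2

Since $k+1\le q^k$, we have $(kM+1)^r\le q^{3kr}$. Before padding, the diameter networks have at most $q^{3kr}+M+2m$ vertices, and the radius networks have at most $2q^{3kr}+M$. Both numbers are at most $3q^{3kr}\le q^\lambda$.

In both families the cut has $M$ edges, and the universe has size at least $m-1=\Omega(qM)$. Once the sides are padded to fixed sizes totalling $n$, Lemma 4 shows that deciding disjointness takes
$$\Omega(q/\log n)\text{ rounds}. \tag{3}$$
Here the endpoints of the cut edges receive fixed identifiers, and each player assigns the remaining identifiers on their own side.

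**Proof of Theorem 1.** Take $q=\lfloor n^{1/\lambda}\rfloor\ge2$. Bob's vertex set is fixed, and Alice adds leaves until the network has exactly $n$ vertices. By Lemmas 9 and 10, an algorithm for either task decides disjointness on the corresponding family. Now apply (3). ∎

**Proof of Theorem 2.** Take $q=\lfloor(n/\beta)^{1/(2\lambda)}\rfloor\ge2$. In the unpadded networks, replace every edge by a path of length $\beta$. Give the inner vertices of the subdivided cut edges to Alice, so that the cut still has $M$ edges.

A graph on $\nu\le q^\lambda$ vertices becomes a graph on at most
$$\nu+(\beta-1)\binom\nu2\le\frac{\beta\nu^2}2\le\frac n2$$
vertices. Each player attaches leaves to one original vertex on their side, bringing the sides to sizes $\lceil n/2\rceil$ and $\lfloor n/2\rfloor$.

Distances between original vertices are multiplied by $\beta$, and every new vertex is within distance $\beta$ of an original one. The networks therefore have diameter $O(\beta k)$. By Lemmas 9 and 10:

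- in the first family, the diameter is at most $\beta(k+6)$ for disjoint inputs and at least $\beta(2k-1)$ otherwise;
- in the second family, the radius is at least $\beta(2k-1)$ for disjoint inputs and at most $\beta(k+4)$ otherwise.

Since $\varepsilon(k+6)>14$, we have
$$(2-\varepsilon)\,\beta(k+6)+\beta<\beta(2k-1).$$
So a $(2-\varepsilon,\beta)$-approximation decides disjointness in either family, and (3) applies. ∎

## 7. Eccentricities: proof of Theorem 3

Here only selected vertices need small eccentricity, so no completion is necessary. We combine the encoding of inputs by missing edges, as in [FHW], with pendant paths, as used for sequential eccentricities in [BRSVW].

Put $\ell=\lceil(4+\beta)/\varepsilon\rceil$ and $N=\lfloor\sqrt{n/(4\ell)}\rfloor$, and assume $N\ge2$. Let $S,T$ be disjoint sets of size $N$, and fix $s_0\in S$ and $t_0\in T$. The inputs $X,Y$ are subsets of $(S\setminus\{s_0\})\times(T\setminus\{t_0\})$.

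- Alice has the vertices $S\cup T$. For each $(s,t)\in(S\times T)\setminus X$, she adds an $s$–$t$ path of length $\ell$. At each $t\in T$, she adds a pendant path of length $\ell$ ending at a new vertex $t^*$.
- Bob has copies $S'\cup T'$. For each $(s,t)\in(S\times T)\setminus Y$, he adds an $s'$–$t'$ path of length $\ell$.
- The $2N$ cut edges join each vertex of $S\cup T$ to its copy.

All added paths have new inner vertices. Each side has at most $2\ell N^2\le n/2$ vertices. Pad the sides to sizes $\lceil n/2\rceil$ and $\lfloor n/2\rfloor$ with leaves at $t_0$ and $t_0'$.

The paths for pairs involving $s_0$ or $t_0$ are always present. So the network is connected with diameter $O(\ell)$, and every vertex is within distance $\ell$ of $T\cup T'$.

If $X\cap Y=\emptyset$, then every pair $(s,t)$ has a path on at least one side. Each $s\in S$ is then within distance $\ell+2$ of every vertex of $T\cup T'$. Its eccentricity is at most $2\ell+2$.

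If $(s,t)\in X\cap Y$, contract the cut edges, which does not increase distances. Apart from pendant trees, the result is a bipartite multigraph on $S\cup T$ with each edge replaced by a path of length $\ell$. This multigraph has no edge $st$, so $d(s,t)\ge3\ell$. Hence $s$ has eccentricity at least $d(s,t^*)\ge4\ell$.

By the choice of $\ell$, we have $(2-\varepsilon)(2\ell+2)+\beta<4\ell$. So the outputs at $S$ decide disjointness. Lemma 4 gives a lower bound of
$$\Omega\!\left(\frac{(N-1)^2}{2N\log n}\right)=\Omega\!\left(\frac{\sqrt n}{\log n}\right)$$
rounds. ∎

## 8. Two further consequences

**Corollary 11.** For every fixed $0<\varepsilon\le1$, a $(2-\varepsilon)$-approximation of diameter or radius requires $n^{\Omega(\varepsilon/\log(2/\varepsilon))}$ rounds even when messages consist of $O(\log n)$ qubits.

*Proof.* We follow the simulation approach of Le Gall and Magniez [LM], using the networks of Theorem 2 with $\beta=1$. A $\tau$-round algorithm gives a quantum protocol for disjointness with $O(\tau)$ messages and $O(\tau M\log n)$ qubits. A bounded-error quantum protocol with $t$ messages for disjointness on a universe of size $m$ needs $\Omega(m/t^2)$ qubits [JRS]. Hence $\tau^3=\Omega(q/\log n)$, where $q=\lfloor n^\delta\rfloor$. ∎

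The second consequence concerns approximate proof-labeling schemes [CPP]. A prover labels the nodes. Each node then deterministically accepts or rejects after seeing its own and its neighbors' identifiers and labels.

**Corollary 12.** Fix $k\ge6$. Suppose every network of diameter at most $k+4$ has a labeling accepted by all nodes, and no network of diameter at least $2k-1$ has one. Then labels of $\Omega(n^{1/\lambda})$ bits are necessary.

*Proof.* Use the networks of Theorem 1(a), and suppose labels have at most $L$ bits. Fix an accepted labeling of $G_{X,E(H)\setminus X}$ for each of the $2^m$ sets $X$.

If $2M(L+1)<m$, then two distinct sets $X,X'$ give the same labels to all $2M$ endpoints of cut edges. Name them so that $X\not\subseteq X'$. Label $G_{X,E(H)\setminus X'}$ using Alice's labels for $X$ and Bob's labels for $X'$. Every node has a view that it accepted before. But the diameter is at least $2k-1$ by Lemma 9, a contradiction. Thus $L+1\ge m/(2M)\ge q/8$. ∎

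## 9. What remains open

Theorem 2 determines the approximation threshold for diameter and radius, but not the exact exponent at each ratio. For ratio $2-\varepsilon$ with a constant additive error, the optimal exponent now lies between $\Omega(\varepsilon/\log(1/\varepsilon))$ and $O(1/\log(1/\varepsilon))$ as $\varepsilon\to0$. For diameter ratios below $11/6$, the exponents of [GKP] remain larger than ours.
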